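\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Guts}{\operatorname{Guts}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}
\newcommand{\cut}{\backslash\backslash}

\begin{document}

\title{Volumes of hyperbolic Haken 3-manifolds and renormalized volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper gives a lower bound for the volume of a hyperbolic Haken 3-manifold
which takes into account how the two sides of an incompressible surface are
glued together. Let $S$ be an incompressible surface in a finite volume
hyperbolic 3-manifold $M$, and let $M\cut S$ be the result of cutting along it.
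Agol \cite{Ag1} proved that $\Vol(M)\geq -2V_3\chi(\Guts(M\cut S))$, where
$V_3$ is the volume of the regular ideal tetrahedron. Using Perelman's work,
Agol, Storm and Thurston \cite{AST} improved this to
\begin{equation}\label{AST}
\Vol(M)\geq \Vol(\Guts(M\cut S))\geq -V_{oct}\,\chi(\Guts(M\cut S)).
\end{equation}
The second inequality is Miyamoto's \cite{Miy}, and $V_{oct}\approx 3.66$ is the
volume of the regular ideal octahedron. As far as we know, \eqref{AST} is still
the best general bound of this kind. However, it depends only on $M\cut S$. It
says nothing when the guts are empty, and its error is unbounded for surfaces of
a fixed genus.

We replace the volume of the guts by a larger topological invariant $\cV(M,S)$.
For closed $S$, put the same conformal structure on both sides of $S$, take the
renormalized volume of the corresponding hyperbolic structure on $M\cut S$, and
minimize over the conformal structure. We show that
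$$\Vol(\Guts(M\cut S))\leq \cV(M,S)\leq \Vol(M)\leq \cV(M,S)+7\pi|\chi(S)|.$$
The first inequality is strict unless $\Vol(M)$ already equals the volume of the
guts. So the new bound beats the first inequality of \eqref{AST} for every pair
$(M,S)$ for which that is possible, and its error is at most $7\pi|\chi(S)|$. One
consequence is that, for an acylindrical surface in a closed manifold, the
excess of $\Vol(M)$ over the volume of the guts is coarsely the Weil--Petersson
distance between the two sides of $S$, with constants depending only on the
genus.

Several ideas come from earlier work. Cutting along a least area surface,
smoothing, and applying Perelman's theorem is the method of \cite{AST}. Without
strictness, the first inequality above is due to Bridgeman, Brock and Bromberg
\cite{BBB1} in the convex cocompact case; see also Storm \cite{St} and Vargas
Pallete \cite{VP1,VP2}. We follow \cite{BBB1} in studying structures with small
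Schwarzian derivative. Our gluing lemma is a bracketing argument of a kind
familiar in the study of Yamabe invariants (compare \cite{AB}). McCormick
\cite{Mc}, adapting an argument of Reiris, bounds the renormalized volume of a
manifold with a spherical end by transplanting it into a closed hyperbolic
manifold, and Section \ref{lower} makes a similar transplant for ends of higher
genus. A recent preprint of Rudd \cite{Ru} concerns scalar curvature, volume and
Weil--Petersson translation length. We have not been able to consult its text,
and it may overlap with our upper bound for fibered manifolds.

The main theorem is stated in Section \ref{defs} and illustrated in Section
\ref{examples}. Its proof occupies Sections \ref{ends}--\ref{guts}, and Sections
\ref{acyl} and \ref{cyclic} contain applications.

\section{Definitions and statement of the main theorem}\label{defs}

All 3-manifolds are orientable. An \emph{incompressible} surface is nonempty,
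properly embedded, two-sided and $\pi_1$-injective. It may be disconnected, but
no component may be a sphere or boundary parallel. In a finite volume hyperbolic
manifold, each component then has $\chi<0$.

Let $\|Y\|$ be the Gromov norm of $(Y,\partial Y)$. If $Y$ is irreducible and
its boundary is empty or consists of incompressible tori, then $V_3\|Y\|$ is the
total volume of the hyperbolic pieces of $Y$ \cite{So}. The \emph{guts} of
$M\cut S$ are what remains after removing the characteristic submanifold, as in
\cite{Ag1}. We write $\Vol(\Guts(M\cut S))$ for their volume in the hyperbolic
metric with totally geodesic boundary. It equals $\frac12V_3$ times the Gromov
norm of the double of $M\cut S$ along the two copies of $S$.

Call a compact 3-manifold $N$ \emph{admissible} if it is irreducible and
atoroidal, its boundary is incompressible, and each component has a boundary
component of genus at least two. Let $\partial_0N$ be the union of the boundary
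components which are not tori, and let $DN$ be the double along $\partial_0N$.
By the theorems of Thurston and Ahlfors--Bers, each point $Z$ of the
Teichm\"uller space $\cT(\partial_0N)$ determines a geometrically finite
hyperbolic structure $N_Z$ on the interior of $N$. Its conformal boundary is $Z$,
and its cusps are the tori of $\partial N$. We write $V_R(N_Z)$ for its
\emph{renormalized volume}, summed over components. The definition is recalled in
\eqref{VR}.

Now let $S$ be incompressible in a finite volume hyperbolic manifold $M$.
\begin{itemize}
\item If $S$ is closed, let $Y$ be the compact core of $M$, let $\Sigma=S$, and
let $k=1$.
\item Otherwise, let $(Y,\Sigma)$ be the double of the compact core and of $S$
along the boundary tori which meet $S$, and let $k=2$.
\end{itemize}
In both cases $\Sigma$ is closed and incompressible, and $N=Y\cut\Sigma$ is
admissible. Indeed, every $\mathbb Z^2$ in $\pi_1Y$ is conjugate into a cusp
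torus, and the tori along which we doubled cannot be homotoped off $\Sigma$,
because $S$ is boundary incompressible. We have $\chi(\Sigma)=k\chi(S)$ and
\begin{equation}\label{norms}
V_3\|Y\|=k\Vol(M),\qquad \tfrac12V_3\|DN\|=k\Vol(\Guts(M\cut S)).
\end{equation}
The surface $\partial_0N$ consists of two copies of $\Sigma$, so each
$X\in\cT(\Sigma)$ gives a point $(X,X)\in\cT(\partial_0N)$. Define
$$\cV(M,S)=\frac1k\inf_{X\in\cT(\Sigma)}V_R(N_{(X,X)}).$$

\begin{theorem}\label{main}
Let $S$ be an incompressible surface in a finite volume hyperbolic 3-manifold
$M$. Then:
\begin{enumerate}
\item $\Vol(M)\geq\cV(M,S)$;
\item $\Vol(M)\leq \cV(M,S)+7\pi|\chi(S)|$;
\item $\cV(M,S)\geq\Vol(\Guts(M\cut S))$, and this inequality is strict unless
$\Vol(M)=\Vol(\Guts(M\cut S))$.
\end{enumerate}
\end{theorem}

For closed $M$, the exceptional case in (3) occurs only when $S$ is homotopic to
a totally geodesic surface, by the rigidity statement of \cite{AST}.

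Part (1) will follow from an inequality for manifolds with boundary. Let $R$
denote scalar curvature and $R_-=\max(-R,0)$. Let $H$ be the sum of the principal
curvatures of the boundary, positive for a round ball. For a compact Riemannian
3-manifold $(W,g)$, put
$$E(W,g)=\int_W (R_-/6)^{3/2}\,dv .$$
If $R\geq-6$ then $E\leq\Vol$, with equality for hyperbolic metrics.

\begin{theorem}\label{boundary}
Let $g$ be a metric on an admissible manifold $N$ with $H\geq0$ on $\partial N$,
and let $Z$ be the conformal class of $g$ on $\partial_0N$. Then
$E(N,g)\geq V_R(N_Z)$. In particular, if $R\geq-6$, then
$\Vol(N,g)\geq V_R(N_Z)$.
\end{theorem}

The corresponding inequality of \cite{AST} has $\frac12V_3\|DN\|$ on the right.
By \cite{BBB1}, when $\partial N$ has no tori this number is the infimum of
$V_R(N_Z)$ over all $Z$.

\section{Examples}\label{examples}

\begin{example}
If $S$ is totally geodesic, then $\Vol(M)$, $\cV(M,S)$ and the volume of the guts
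coincide. So Theorem \ref{main}(1) is sharp.
\end{example}

\begin{example}
Let $M$ be the mapping torus of a pseudo-Anosov map $\varphi$ of a closed surface
$S$. The guts are empty, and \eqref{AST} gives no information. Write $Q(X,X')$
for the quasifuchsian manifold with conformal boundary $X\sqcup X'$. Theorem
\ref{main} gives
$$\Vol(M)\geq\inf_X V_R(Q(X,\varphi X))>0.$$
The same strict positivity holds whenever $M\cut S$ is a book of $I$-bundles.
\end{example}

\begin{example}
Take two copies of a compact hyperbolic manifold with connected totally geodesic
boundary $S$, and glue them by the $n$th power of a pseudo-Anosov map. The bound
\eqref{AST} does not depend on $n$. By Section \ref{acyl}, the volume grows
linearly in $n$, and $\cV$ stays within $7\pi|\chi(S)|$ of it.
\end{example}

\section{Ends and renormalized volume}\label{ends}

Fix an admissible $N$ and a point $Z\in\cT(\partial_0N)$. Let $h$ be the
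hyperbolic metric in the class $Z$, with area form $da$ and total area
$A=2\pi|\chi(\partial_0N)|$. Let $q$ be the holomorphic quadratic differential on
$Z$ given by the Schwarzian derivatives of the Riemann maps of the components of
the domain of discontinuity, and let $\beta=|q|/h$. The Kraus--Nehari theorem
\cite{Ne} gives
$$\beta<3/2 .$$
(Equality at a point would force a component to be the complement of a circular
arc, which is impossible for the domain of a closed surface group.)

For a self-adjoint endomorphism $B$ of $T\partial_0N$ and functions $a(s),b(s)$,
define a tensor on $\partial_0N\times\mathbb R$ by
$$G(a,b)=ds^2+h\big((a+bB)\,\cdot\,,(a+bB)\,\cdot\,\big).$$
Epstein's construction \cite{Ep,KS} gives a smooth map
$\Phi:\partial_0N\times\mathbb R\to N_Z$ such that each $s\mapsto\Phi(x,s)$ is a
geodesic tending to $x$. For large $s$, it is a diffeomorphism onto a
neighborhood of the conformal boundary. It pulls the hyperbolic metric back to
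$G(\cosh s,e^{-s})$, where $h(B\cdot,\cdot)$ is, up to sign,
$\operatorname{Re}q$. From now on $B$ denotes this endomorphism. It has
eigenvalues $\pm\beta$ and satisfies the Codazzi equation $d^\nabla B=0$.

\begin{lemma}\label{curvature}
Where $a>|b|\beta$, the metric $G(a,b)$ has volume form $J\,ds\,da$, with
$J=a^2-b^2\beta^2$. The level sets of $s$ have principal curvatures
$(a'\pm b'\beta)/(a\pm b\beta)$ and mean curvature $J'/J$, and
\begin{equation}\label{scal}
RJ=-2-2(2aa''+a'^2)+2\beta^2(2bb''+b'^2).
\end{equation}
\end{lemma}

\begin{proof}
Put $f_\pm=a\pm b\beta$, so that $J=f_+f_-$. The shape operator of a level set is
$(a+bB)^{-1}(a'+b'B)$, which gives all but the last claim. Since $a+bB$ is a
Codazzi tensor, the level set has Levi-Civita connection
$(a+bB)^{-1}\nabla(a+bB)$, and hence Gauss curvature $-1/J$. The Gauss and
Riccati equations give
$$R=-\frac2J-2\Big(\frac{f_+''}{f_+}+\frac{f_-''}{f_-}
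+\frac{f_+'f_-'}{f_+f_-}\Big),$$
which is \eqref{scal}.
\end{proof}

For large $s$, let $C_s\subset N_Z$ be the finite volume region bounded by
$\Phi(\partial_0N\times\{s\})$. By the lemma,
\begin{equation}\label{VR}
V_R(N_Z)=\Vol(C_s)-A\int_0^s\cosh^2t\,dt-\tfrac12e^{-2s}\int\beta^2\,da
\end{equation}
does not depend on $s$. The right side equals
$\Vol(C_s)-\frac14\int_{\partial C_s}H-\frac12sA$, so this is the usual
renormalized volume, normalized as in \cite{BBB1}. It is multiplicative under
finite covers. When the convex core has totally geodesic boundary it is the
volume of that core, and for Fuchsian structures it is zero.

The function $V_R$ is smooth on $\cT(\partial_0N)$, and its derivative along a
Beltrami differential $\mu$ is $\operatorname{Re}\int q\mu$. See \cite{KS} and
\cite[Theorem 1.1]{BBB2}, and \cite{GMR,VP1} for manifolds with cusps. So the
norm of $dV_R$ dual to the Teichm\"uller metric $d_T$ is a fixed multiple of
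$\int\beta\,da$.

\begin{lemma}\label{embed}
Let $\psi$ be a smooth function on $\partial_0N$. Suppose that
$\cosh s>e^{-s}\beta$ on $\{s\geq\psi\}$, and that all the graphs $s=\psi+t$,
$t\geq0$, are strictly convex. Then $\Phi$ embeds $\{s\geq\psi\}$. The region
$C_\psi$ bounded by the graph of $\psi$ is isotopic to $C_s$ for large $s$, and
\begin{equation}\label{volpsi}
\Vol(C_\psi)=V_R(N_Z)+\int\Big(\int_0^{\psi}\cosh^2t\,dt
+\tfrac12e^{-2\psi}\beta^2\Big)da .
\end{equation}
\end{lemma}

\begin{proof}
The map $\Phi$ is a local isometry near $\{s\geq\psi\}$, and is proper on this
set. So the set of $t\geq0$ for which $\Phi$ is injective on $\{s\geq\psi+t\}$ is
open in $[0,\infty)$, and it contains all large $t$.

To see that it is closed, suppose that $\Phi$ is injective on $\{s>\psi+t\}$, but
that distinct points $p_1,p_2$ of $\{s\geq\psi+t\}$ have the same image $p$. By
strict convexity, the image of the part of $\{s>\psi+t\}$ near $p_j$ contains an
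initial open segment of each geodesic ray from $p$ whose direction lies in a
certain closed half-space. Two closed half-spaces of $T_pN_Z$ share a nonzero
vector. So the two images overlap, a contradiction.

Formula \eqref{volpsi} follows from \eqref{VR} by integrating $J$.
\end{proof}

Since $\beta<3/2$, we have $\sinh s>e^{-s}\beta$ for $s\geq\log2$. So the lemma
applies to the constant function $\psi=\log2$.

\section{Conformal gluing}\label{gluing}

We need two results, in the form in which they appear in \cite[Theorem 3.1 and
Proposition 4.1]{AST}.

\begin{itemize}
\item (Perelman) A metric with $R\geq-6$ on a closed 3-manifold $Y$ has volume at
least $V_3\|Y\|$. By scaling, if $\|Y\|>0$ then $Y$ has no metric with $R\geq0$.
\item (Miao \cite{Mia}) Suppose a metric $g'$ on a closed manifold is obtained by
gluing smooth metrics isometrically along minimal boundaries. Then there are
smooth metrics $g_\delta$ converging uniformly to $g'$, equal to $g'$ outside the
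$\delta$-neighborhood of the seam, with scalar curvature bounded below
independently of $\delta$.
\end{itemize}

The next lemma shows that the gluing only has to be conformal.

\begin{lemma}\label{glue}
Let $(W,g)$ be a compact Riemannian 3-manifold. Let $Y$ be obtained by
identifying some components of $\partial W$ in pairs, by diffeomorphisms
$\sigma$ such that
$$\sigma^*g=\lambda^2g,\qquad H+\lambda\,(H\circ\sigma)\geq0$$
for positive functions $\lambda$. Suppose that $Y$ is irreducible, and that the
remaining boundary components are incompressible tori with $H\geq0$. Then
$V_3\|Y\|\leq E(W,g)$.
\end{lemma}

\begin{proof}
Doubling along $\partial Y$ doubles both sides. So we may assume that $Y$ is
closed and connected, and that $\|Y\|>0$. Put
$$Q_g(f)=\int_W(8|\nabla f|^2+Rf^2)\,dv+2\int_{\partial W}Hf^2 .$$
The metric $u^4g$ has scalar curvature $u^{-5}(-8\Delta u+Ru)$ and mean curvature
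$u^{-3}(4\partial_\nu u+Hu)$. It follows that $Q_{u^4g}(w)=Q_g(uw)$.

By prescribing $u$ and $\partial_\nu u$ on $\partial W$, choose a smooth $u>0$
such that $g'=u^4g$ has minimal boundary and each $\sigma$ is an isometry of
$g'$. The latter condition says that $u\circ\sigma=\lambda^{-1/2}u$. Let $w$ be a
smooth function on $Y$ and $f=uw$. A pair of glued components contributes
$2\int(H+\lambda\,H\circ\sigma)f^2\geq0$ to $Q_g(f)$. So H\"older's inequality
gives
\begin{equation}\label{holder}
Q_{g'}(w)=Q_g(f)\geq-\int R_-f^2\,dv
\geq-6\,E(W,g)^{2/3}\Big(\int w^6\,dv_{g'}\Big)^{1/3}.
\end{equation}

Let $g_\delta$ be Miao's smoothings of $g'$. Since $\|Y\|>0$, the conformal class
of $g_\delta$ has negative Yamabe constant, so it contains a metric
$w_\delta^4g_\delta$ with $R=-6$. Let $v_\delta$ be the volume of this metric.
Then $v_\delta\geq V_3\|Y\|$ and $Q_{g_\delta}(w_\delta)=-6v_\delta$. As
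$R(g_\delta)$ is uniformly bounded below,
$$6v_\delta+8\int|\nabla w_\delta|^2\leq C\int w_\delta^2\leq C'v_\delta^{1/3}.$$
Hence $v_\delta$ and $\int|\nabla w_\delta|^2$ are bounded. By H\"older's
inequality, the integral of $w_\delta^2$ over the $\delta$-neighborhood of the
seam tends to zero. Together with the uniform convergence of $g_\delta$ and the
lower bound on $R(g_\delta)$, this gives
$$Q_{g'}(w_\delta)\leq -6v_\delta+o(1),\qquad
\int w_\delta^6\,dv_{g'}=v_\delta+o(1).$$
Now \eqref{holder} yields $v_\delta\leq E(W,g)^{2/3}v_\delta^{1/3}+o(1)$. Since
$v_\delta$ is bounded and at least $V_3\|Y\|>0$, the lemma follows.
\end{proof}

We will apply this to manifolds with rank two cusps after \emph{truncating}
them. Write a cusp as $dt^2+e^{-2t}g_{flat}$. Replace $e^{-t}$ by $e^{-T}f(t-T)$,
where $f$ is a fixed positive smooth function with $f(t)=e^{-t}$ for $t\leq0$ and
$f$ constant for $t\geq1$, and cut off at $t=T+2$. The new metric is a product
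near its torus boundary. Its curvature is bounded independently of $T$, so $E$
changes by $O(e^{-2T})$.

\section{Lower bound on volume}\label{lower}

We first prove Theorem \ref{boundary}, and then deduce Theorem \ref{main}(1). Two
more results will be used.

\begin{itemize}
\item (Brooks \cite{Bro}) A geometrically finite Kleinian group has arbitrarily
small quasiconformal deformations which are contained in discrete groups of
finite covolume.
\item (Agol \cite{Ag2}, Wise \cite{Wi}) Finitely generated subgroups of the
fundamental group of a finite volume hyperbolic 3-manifold $Y_0$ are separable.
By Scott's criterion \cite{Sco}, any compact subset of the corresponding cover
embeds in an intermediate finite cover of $Y_0$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{boundary}]
We may assume that $N$ is connected. The proof has four steps.\newline
Step 1: Arrange that $N_Z$ covers a finite volume manifold.\newline
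Step 2: Embed a large part of $N_Z$ in a finite volume manifold.\newline
Step 3: Remove this part and attach a nearly Fuchsian collar.\newline
Step 4: Glue in $(N,g)$ and compare volumes.

\smallskip
Step 1: By Brooks' theorem, there are points $Z_i\to Z$ for which the group of
$N_{Z_i}$ lies in a lattice. Choose metrics $g_i\to g$ in $C^\infty$ which induce
$Z_i$ on $\partial_0N$. After multiplying by conformal factors which tend to $1$
in $C^\infty$ and have suitable normal derivatives, we may assume that
$H(g_i)=H(g)\geq0$. Both sides of the desired inequality converge. So we may
assume that the group $\Gamma$ of $N_Z$ lies in a lattice.

Let $\Gamma_0$ be a torsion-free, orientation-preserving subgroup of finite index
in this lattice. Both sides are multiplicative under finite covers, so we may
replace $\Gamma$ by $\Gamma\cap\Gamma_0$. Then $N_Z$ covers
$Y_0=\mathbb H^3/\Gamma_0$.

\smallskip
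Step 2: Fix a large $r$. Remove from $C_{r+1}$ small open neighborhoods of its
cusps, each of which covers an embedded cusp neighborhood of $Y_0$. What remains
is compact and connected, and embeds in a finite cover $Y_1$ of $Y_0$. Each
removed neighborhood covers a cusp neighborhood of $Y_1$, with degree one because
its boundary torus embeds. By connectedness, the image of the compact part does
not enter these neighborhoods. So all of $C_{r+1}$ embeds isometrically in $Y_1$.

\smallskip
Step 3: Fix a smooth function $\theta$ with $\theta=0$ on $(-\infty,\frac13]$ and
$\theta=1$ on $[\frac23,\infty)$. Give $P=\partial_0N\times[0,r+1]$ the metric
$G(\cosh s,b)$, where $b=\theta(s-r)e^{-s}$. Near $s=r+1$ this is the metric of
$N_Z$. So
$$W_r=P\cup(Y_1\setminus\operatorname{int}C_{r+1})$$
is a smooth Riemannian manifold. Its boundary $\{s=0\}$ is totally geodesic, with
metric $h$.

The metric on $P$ is hyperbolic for $s\leq r$. For $r\leq s\leq r+1$, formula
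\eqref{scal} gives
$$(R+6)J=2\beta^2(2bb''+b'^2-3b^2)=O(e^{-2r}).$$
There $J$ is comparable to $e^{2r}$, so
$(R_-/6)^{3/2}J\leq J+O(e^{-2r})$. Since $J\leq\cosh^2s$, we obtain
$$E(P)\leq A\int_0^{r+1}\cosh^2s\,ds+O(e^{-2r}).$$
By \eqref{VR}, therefore,
$$E(W_r)=\Vol(Y_1)-\Vol(C_{r+1})+E(P)\leq\Vol(Y_1)-V_R(N_Z)+O(e^{-2r}).$$
The implied constant does not depend on $Y_1$. Truncate the cusps of $W_r$ deeply
enough to preserve this estimate.

\smallskip
Step 4: Glue $(N,g)$ to $W_r$ by the identity of $\partial_0N$. This map is
conformal, both sides have $H\geq0$, and the result is homeomorphic to the
compact core of $Y_1$. Lemma \ref{glue} gives
$$\Vol(Y_1)\leq E(N,g)+\Vol(Y_1)-V_R(N_Z)+O(e^{-2r}).$$
Cancel $\Vol(Y_1)$ and let $r\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Let $\epsilon>0$. Truncating the cusps of $M$, and doubling if $k=2$, gives a
metric $g$ on $Y$ which is a product near $\partial Y$ and has
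$E(Y,g)\leq k\Vol(M)+\epsilon$.

Choose one component of $\Sigma$ from each parallelism class, and minimize area
in its homotopy class. By \cite{FHS,HS}, the minimizers exist and have disjoint
images, and each is either an embedding or a double cover of an embedded
one-sided surface. They miss $\partial Y$ by the maximum principle. Homotopic
incompressible surfaces are isotopic, so cutting $Y$ along these images gives a
manifold $N'$ which is $N$ with some $I$-bundle components deleted. The deleted
components are products between parallel components of $\Sigma$, and
neighborhoods of the one-sided surfaces.

Let $X\in\cT(\Sigma)$ be the conformal structure induced by the minimizers, with
parallel components given the same structure. On each deleted component, the
conformal boundary is invariant under the involution of the $I$-bundle. So that
component of $N_{(X,X)}$ is Fuchsian, and has $V_R=0$. Since $H=0$ on
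$\partial N'$, Theorem \ref{boundary} gives
$$k\,\cV(M,S)\leq V_R(N_{(X,X)})\leq E(N',g)=E(Y,g)\leq k\Vol(M)+\epsilon.
\qedhere$$
\end{proof}

\section{Upper bound on volume}\label{upper}

\begin{lemma}\label{collar}
Let $N$ be admissible and $Z\in\cT(\partial_0N)$. One can attach a collar to
$C_{\log2}$, satisfying the conditions of Lemma \ref{glue} along the seam, so
that the new boundary is minimal and has conformal class $Z$, and the total value
of $E$ is less than $V_R(N_Z)+\frac74A$.
\end{lemma}

\begin{proof}
At $s=\log2$ we have $\cosh s=\frac54$, $\sinh s=\frac34$ and $e^{-s}=\frac12$.
So $\partial C_{\log 2}$ has mean curvature $(\frac{15}8+\frac12\beta^2)/J$, and
by \eqref{volpsi},
$$\Vol(C_{\log2})\leq V_R(N_Z)+
\Big(\frac{\log2}2+\frac{15}{32}+\frac9{32}\Big)A .$$
Attach $\partial_0N\times[0,\frac25]$ with the metric $G(a,b)$, where $a=\frac54$
and $b=\frac12-\frac54s$. The gluing at $s=0$ is an isometry, and the two outward
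mean curvatures there have sum
$$\Big(\frac{15}8+\frac12\beta^2-\frac54\beta^2\Big)\Big/J>0,$$
because $\beta^2<\frac94$. By \eqref{scal}, on the collar
$$(R+6)J=-2+\frac{25}8\beta^2+\frac{75}8-6b^2\beta^2>0 .$$
So the collar has $E\leq\Vol\leq\frac25\cdot\frac{25}{16}A=\frac58A$. At
$s=\frac25$ we have $b=0$ and $J'=0$, so the new boundary is minimal with metric
$\frac{25}{16}h$. Finally, $\frac12\log2+\frac34+\frac58<\frac74$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Apply Lemma \ref{collar} with $Z=(X,X)$, truncate the cusps, and glue the two
copies of $\Sigma$ to recover $Y$. Here $A=4\pi k|\chi(S)|$. Lemma \ref{glue} and
\eqref{norms} give, for every $X$,
$$k\Vol(M)\leq V_R(N_{(X,X)})+7\pi k|\chi(S)|. \qedhere$$
\end{proof}

\section{Comparison with the guts}\label{guts}

When the Schwarzian derivative is small on average, the error in Lemma
\ref{collar} can be made small too.

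\begin{lemma}\label{small}
Let $N$ be admissible. Let $Z_i,Z_i'\in\cT(\partial_0N)$ satisfy
$d_T(Z_i,Z_i')\to0$ and $\int\beta_i\,da\to0$, where $\beta_i$ is the function
$\beta$ for $Z_i$. Then there are metrics $g_i$ on $N$ with $H\geq0$, inducing
$Z_i'$ on $\partial_0N$, such that $E(N,g_i)\leq V_R(N_{Z_i})+o(1)$.
\end{lemma}

\begin{proof}
Fix $\delta\in(0,1)$ and drop the index $i$. Terms written $o(1)$ tend to zero as
$i\to\infty$ with $\delta$ fixed, and $C$ denotes constants depending only on
$\delta$. Norms are taken with respect to $h$, and balls and convolutions are
taken in the universal cover.

We start with two estimates. First, $Z'$ is represented by a hyperbolic metric
$h'$ with $\|h'-h\|_{C^2}=o(1)$. To get it, pull back by the barycentric
extension of the boundary map. This extension is conformally natural and depends
continuously on the boundary map in the $C^\infty$ topology \cite{DE}, so the
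estimate is uniform. Second, let $\bar\beta(x)$ be the integral of $\beta$ over
the unit ball about $x$. Since $q$ is holomorphic, $|\nabla^jB|\leq c_j\bar\beta$
for universal constants $c_j$. The function $\bar\beta$ is bounded, and
$\int\bar\beta\,da=o(1)$ by Fubini's theorem.

\smallskip
Step 1: Choose a cutoff height. Let $K=\{\beta\geq\delta/2\}$, and let $L\geq1$ be
a constant to be chosen. Convolve the function
$$\max\{0,\min\{1,\,2-d(\cdot,K)/L\}\}$$
with a fixed smooth nonnegative radial kernel of mass one supported in the unit
ball. Add $\delta$, and call the result $\psi$. Then $\delta\leq\psi\leq1+\delta$,
with $\psi=1+\delta$ on $K$ and $\psi=\delta$ outside the closed
$(2L+1)$-neighborhood $U$ of $K$. Each derivative of $\psi$ is $O(1/L)$.

On $\{s\geq\psi\}$, either $s\geq1$, or $s\geq\delta$ and $\beta<\delta/2$. In
both cases
$$\cosh s-e^{-s}\beta\geq\tfrac12,\qquad \sinh s-e^{-s}\beta\geq\tfrac\delta2 .$$
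By Lemma \ref{curvature}, the level sets of $s$ have principal curvatures at
least $\delta/8$ in this region. The Hessian of $\psi$ with respect to the
hyperbolic metric is $O(1/L)$ there, uniformly in $s$. So we can choose $L$,
depending only on $\delta$, such that all the graphs $s=\psi+t$, $t\geq0$, are
strictly convex. Then Lemma \ref{embed} applies.

If $x\in U$, the ball of radius $2L+2$ about $x$ contains a unit ball centered at
a point of $K$. So the integral of $\beta$ over it is at least a fixed positive
multiple of $\delta$. Integrating over $x\in U$ gives
$\operatorname{Area}(U)\leq C\int\beta\,da=o(1)$. By \eqref{volpsi},
$$\Vol(C_\psi)=V_R(N_Z)+A\int_0^\delta\cosh^2t\,dt+o(1).$$

\smallskip
Step 2: Correct the conformal class. On the collar $\psi\leq s\leq\psi+\delta$,
use the coordinate $t=s-\psi(x)$. Let $g_1$ be the hyperbolic metric of $N_Z$ in
these coordinates, and let $g_0=dt^2+\cosh^2(t+\delta)h'$, which is also
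hyperbolic. With $\theta$ as in Section \ref{lower}, give the collar the metric
$$g=(1-\theta(t/\delta))\,g_1+\theta(t/\delta)\,g_0 .$$
This extends the metric of $C_\psi$ smoothly. The new boundary has conformal
class $Z'$ and $H=2\tanh2\delta>0$.

Both $g_0$ and $g_1$ are $C$-bilipschitz to $dt^2+h$, and have $C^2$ norm at most
$C$ with respect to it. So the part of the collar over $U$ contributes at most
$C\operatorname{Area}(U)=o(1)$ to $E$. Outside $U$ we have $\psi=\delta$, and
$g-g_0$ and its first two derivatives are bounded by $C\bar\beta+o(1)$. Hence
there
$$(R_-/6)^{3/2}dv_g\leq\big(\cosh^2(t+\delta)+C\bar\beta+o(1)\big)\,dt\,da .$$
Adding the contributions and truncating the cusps, we get a metric on $N$ with
$$E\leq V_R(N_Z)+A\int_0^{2\delta}\cosh^2t\,dt+o(1).$$
Now let $\delta\to0$ sufficiently slowly as $i\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3)]
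Let $m$ be the infimum of $V_R(N_Z)$ over all of $\cT(\partial_0N)$, so that
$m\leq k\,\cV(M,S)$. Applying Lemma \ref{glue} to the double of the manifold of
Lemma \ref{collar} shows that $m>-\infty$.

Let $Z_i'$ be any minimizing sequence, say $V_R(N_{Z'_i})\leq m+\eta_i^2$ with
$0<\eta_i\to0$. The Teichm\"uller metric is complete, so Ekeland's variational
principle \cite{Ek} gives points $Z_i$ with
$$d_T(Z_i,Z_i')\leq\eta_i,\qquad V_R(N_{Z_i})\leq V_R(N_{Z_i'}),\qquad
\|dV_R(Z_i)\|\leq\eta_i .$$
The last inequality implies $\int\beta_i\,da\to0$. By Lemma \ref{small}, there
are metrics $g_i$ on $N$ with $H\geq0$, inducing $Z_i'$, such that
$\limsup E(N,g_i)\leq m$. Doubling them and using Lemma \ref{glue} and
\eqref{norms}, we find
$$k\Vol(\Guts(M\cut S))=\tfrac12V_3\|DN\|\leq m\leq k\,\cV(M,S).$$

Suppose that $\cV(M,S)=\Vol(\Guts(M\cut S))$. Then $m=k\,\cV(M,S)$, so we may
take $Z_i'=(X_i,X_i)$. The gluing which recovers $Y$ from $N$ is then conformal
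for $g_i$. Lemma \ref{glue} gives $k\Vol(M)\leq m=k\Vol(\Guts(M\cut S))$, and by
part (1) equality holds.
\end{proof}

\section{Acylindrical surfaces}\label{acyl}

Let $M$ be closed, let $S$ be connected, and suppose that $N=M\cut S$ is
acylindrical. The hyperbolic metric on $N$ with totally geodesic boundary induces
two points $X_+,X_-\in\cT(S)$, one from each side. Let $d$ be the Weil--Petersson
distance between them.

\begin{cor}
There are a constant $c>0$, depending only on the genus of $S$, and a universal
constant $d_0$ such that
$$c\,(d-d_0)\leq\Vol(M)-\Vol(\Guts(N))\leq
3\sqrt{\tfrac\pi2|\chi(S)|}\;d+7\pi|\chi(S)| .$$
\end{cor}

\begin{proof}
Bridgeman, Brock and Bromberg \cite[Theorem A]{BBB2} prove that, for a connected
acylindrical manifold $N'$ without torus boundary whose structure with geodesic
core boundary is $Z_0$,
$$V_R(N'_Z)-V_R(N'_{Z_0})\geq c'\,(d_{WP}(Z,Z_0)-\delta_0).$$
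Here $c'>0$ depends only on the topology of $\partial N'$, and $\delta_0$ is
universal. Apply this to the one or two components of $N$, with $Z=(X,X)$. Since
$d_{WP}(X,X_+)+d_{WP}(X,X_-)\geq d$, we get
$\cV(M,S)\geq\Vol(\Guts(N))+c(d-2\delta_0)$. Theorem \ref{main}(1) now gives the
lower bound.

For the upper bound, move one boundary component from $X_+$ to $X_-$ along a
Weil--Petersson geodesic. As observed by Schlenker \cite{Sch}, the variational
formula and $\beta<3/2$ show that $V_R$ changes by at most
$\frac32\sqrt{2\pi|\chi(S)|}\,d$. Now apply Theorem \ref{main}(2).
\end{proof}

The constants do not depend on $N$. This is an analogue, for acylindrical
surfaces, of Brock's theorem on volumes of mapping tori \cite{Br}.

\section{Cyclic covers}\label{cyclic}

Let $S$ be connected and nonseparating. Let $M_n$ be the $n$-fold cyclic cover
dual to $S$, and regard $S$ as a surface in $M_n$ by choosing one lift. Theorem
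\ref{main} gives
$$0\leq\Vol(M)-\frac{\cV(M_n,S)}n\leq\frac{7\pi|\chi(S)|}n .$$
So these lower bounds converge to the exact volume. For a fiber, one conformal
structure works for all $n$.

\begin{cor}
Let $M$ be the mapping torus of a pseudo-Anosov map $\varphi$ of a closed surface
$S$, and let $X_0$ be the conformal class of a least area fiber. Then for all
$n\geq1$,
$$n\Vol(M)-7\pi|\chi(S)|\leq V_R(Q(X_0,\varphi^nX_0))\leq n\Vol(M).$$
The left inequality holds with any $X\in\cT(S)$ in place of $X_0$.
\end{cor}

\begin{proof}
The least area fiber lifts to an embedded minimal surface in $M_n$. Cut along it
and apply Theorem \ref{boundary} to get the right inequality. The left one is
Theorem \ref{main}(2) for $M_n$.
\end{proof}

Kojima and McShane \cite{KM} and Brock and Bromberg \cite{BB} showed that the
difference between the volume of such a quasifuchsian manifold and $n\Vol(M)$ is
bounded in $n$. The corollary gives a sign to the difference, and an explicit
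bound independent of $\varphi$.

\section{Conclusion}

Several questions remain. Our proof that $\cV(M,S)$ exceeds the volume of the
guts does not give a numerical value for the gap. An effective lower bound for
$\cV$ when the guts are empty would be useful in the study of small volume
manifolds. The constant $7\pi$ comes from a simple choice of collar, and is not
optimal. When $S$ has boundary we defined $\cV$ by doubling, and we have not
shown that this agrees with the infimum of the renormalized volume with rank one
cusps studied in \cite{GMR}. Finally, Agol \cite{Ag1} asked for volume bounds
from genuine laminations. We do not know whether Theorem \ref{main} has an
analogue there.

\end{document}
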